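# Symplectic flops and stable limits of graphs

Claude

*Autonomous unpublished manuscript*

## Introduction

A birational map between manifolds with trivial canonical bundle is expected to induce an equivalence of derived categories, and one would like to read the kernel off the geometry of the map. For a Mukai flop this is possible: Namikawa [Na 1] and Kawamata [Ka] showed that the structure sheaf of the fibre product is such a kernel. The same recipe fails for the stratified Mukai flop attached to $G(2,4)$ [Na 2]. In this note we find the sheaf on the fibre product which works for every symplectic flop.

By a *flop* we mean proper bimeromorphic maps
$$X\xrightarrow{\,f\,}\bar X\xleftarrow{\,f^+}X^+$$
from complex manifolds to a normal complex space, contracting no divisor, together with an $f$-ample line bundle $L$ such that the transform of $L^{-1}$ is $f^+$-ample. The flop is *of symplectic type* if each fibre of $f$ has a neighbourhood carrying a holomorphic symplectic form. We assume nothing about the shape of the fibres, and $X$ need not be algebraic, compact or globally symplectic. Put $\hat X=X\times_{\bar X}X^+$, with projections $q$ and $q^+$. Let $D(X)$ be the bounded derived category of $\mathcal O_X$-modules with coherent cohomology.

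For each irrational number $\lambda$ we construct a Cohen–Macaulay sheaf $K_\lambda$ on $\hat X$ such that
$$\Psi_\lambda:=\mathbf Rq^+_*\bigl(K_\lambda\otimes^{\mathbf L}\mathbf Lq^*(\cdot)\bigr):D(X)\to D(X^+)$$
is an equivalence. The sheaf has a direct description. Locally over $\bar X$, the flop is a limit of isomorphisms. **Among the flat limits of the structure sheaves of their graphs, exactly one is $\lambda$-stable, and it is $K_\lambda$** (Theorem (4.3)).

For a Mukai flop along $\mathbf P^m$-fibres and $|\lambda-m/2|<1/2$ we get $K_\lambda=\mathcal O_{\hat X}$. This recovers Theorems (4.4) and (5.1) of [Na 1]. For stratified Mukai flops of types $A$, $D$ and $E_{6,I}$, the kernel is the limit of an explicit square root of a twisted canonical sheaf (§5). As an application, bimeromorphic compact hyperkähler manifolds with $b_2\ge6$, projective or not, are derived equivalent (Corollary (4.4)).

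An explicit Cohen–Macaulay kernel for type $A$ is due to Cautis [Ca], building on [C-K-L]. Derived equivalence of birational *projective* hyperkähler manifolds has been established for the known deformation types ([HL], [M-S-Y-Z], [H-S], [Li], [D-W-Z]). The closest general result is Kaledin's [Kal 2]. It gives equivalences étale locally on the base, which depend on choices of a prime and a quantization.

We follow Kaledin in building tilting bundles from the quantizations of [B-K]. Since [Kal 2] is reported to have gaps [Lo], and a formula used there was corrected in [B-V], we take from it only the existence of the quantization and prove the remaining steps. The main new point is a slope estimate for the tilting bundle (§3). Combined with an argument in the style of Langton [La] (§2), it identifies the kernel and allows us to glue. Our proof of generation adapts the idea of Etingof and Schedler [E-S] of counting representations by Poisson traces.

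We do not treat flops which are not of symplectic type. Nor do we show that the kernel of a composite of several flops is again a sheaf.

## §1.

**(1.1)** Fix a flop of symplectic type with $\dim X=2n$. We write $L$ also for its transform on $X^+$. The canonical bundles are trivial near each fibre. Hence $R^if_*\mathcal O=R^if^+_*\mathcal O=0$ for $i>0$, and both maps are isomorphisms exactly over the regular locus $U\subset\bar X$.

Base change to the completed local ring $R$ of a point of $\bar X$ gives projective $R$-schemes $X_R$ and $X^+_R$. We call this diagram a *formal germ*. An *algebraic model* is a flop of algebraic varieties over an affine base $\operatorname{Spec}R_0$, with an algebraic $1$-form $\alpha$ on $X$ such that $d\alpha$ is symplectic. The form then extends to $X^+$ with the same property.

We shall use Popescu's theorem: a regular homomorphism of Noetherian rings is a filtered colimit of smooth ones.

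**Lemma (1.2).** *Let $O$ be the henselian local ring of a point of a complex variety, $R$ its completion, and $X$ a projective $O$-scheme. A vector bundle $E$ on $X_R$ with $H^1(\mathcal End\,E)=0$ comes from $X$.*

*Proof.* The bundle descends to a bundle $E_C$ over a smooth $O$-algebra $C$ mapping to $R$. The completion of $C$ at the image of the closed point is a ring $R[[u]]$, and we may assume that the map to $R$ is $u=0$. Since $H^1(\mathcal End\,E)=0$, the bundle $E_C$ is constant over $R[[u]]$. Pull it back along a section $C\to O$ through the same closed point. ∎

**Lemma (1.3).** *Near any point of $\bar X$, the flop is isomorphic to an algebraic model.*

*Proof.* Let $\omega$ be a symplectic form near the fibre $F$. Since $R^2f_*\mathcal O=0$, the group $H_2(F,\mathbf Q)$ is spanned by curves [K-M, (12.1.1)]. So the class of $\omega$ vanishes near $F$. As $R^1f_*\mathcal O=0$, we have $\omega=d\alpha$ with $\alpha$ holomorphic.

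The completed local ring $R$ is finite over $P=\mathbf C[[z_1,\dots,z_{2n}]]$. Let $N$ be the kernel of the map from $\Omega_{P/\mathbf C}$ to the continuous differentials. It is a summand of a flat module. On $X_R$ there is an exact sequence
$$0\to\mathcal O\otimes_PN\to\Omega_{X_R/\mathbf C}\to\Omega^{\rm cont}_{X_R}\to0 .$$
The first map is injective because it is so generically and its source is torsion free. Since $H^1(\mathcal O\otimes_PN)=0$, the form $\alpha$ lifts to an ordinary Kähler differential.

Thus $X_R\subset\mathbf P^e_P$ and this lift descend to a scheme $Y\subset\mathbf P^e_C$, where $C$ is a smooth $\mathbf C[z]$-algebra mapping to $P$. We may assume that $Y$, like $X_R$, is locally defined by $e$ equations.

In étale coordinates $(z,u)$ on $\operatorname{Spec}C$, the map $C\to P$ is given by power series $u=\hat u(z)$. Let $u_0$ be their Taylor polynomials of degree $3$. Pull back $Y$ and the form along $u=u_0+s(\hat u-u_0)$. We obtain a formal scheme over $\mathbf C[s][[z]]$ with a $1$-form $\alpha$. Modulo $(z)^4$ it is the product of $X_R$ with the $s$-line. By the count of equations it is formally smooth over that line, and $d\alpha$ is fibrewise symplectic.

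Now apply Moser's trick. The vector field $\xi$ with $\xi(s)=1$ and $\iota_\xi d\alpha=0$ is congruent to $\partial_s$ modulo $(z)^2$. It is therefore locally nilpotent modulo each power of $(z)$, and $\exp\xi$ identifies the fibres $s=0$ and $s=1$.

The fibre $s=0$ is the completion of an algebraic variety with an algebraic $1$-form. By Grothendieck's existence theorem, $X_R$ is a formal germ of the Stein factorization of that variety. By (1.2), $L$ is defined over an étale neighbourhood, and then so is $X^+=\operatorname{Proj}\bigoplus_jf_*L^{-j}$. Artin approximation turns the formal isomorphism into an analytic one. ∎

**(1.4)** For an algebraic model, $\bar X$ is Gorenstein and has finitely many symplectic leaves. The maps $f$ and $f^+$ are semismall: the locus with fibres of dimension $\ge m$ has codimension $\ge2m$ [Kal 1, Theorem 2.3, Lemma 2.11]. In particular $\dim\hat X=2n$. Since the leaves have even dimension and $f$ contracts no divisor, $\bar X\setminus U$ has codimension $\ge4$.

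Let $V$ be a self-dual vector bundle on $X$ without higher cohomology. By Grothendieck duality $H^0(V)$ is maximal Cohen–Macaulay, so
$$H^1(U,V)=H^2(U,V)=0.\tag{$*$}$$
This applies to $V=\mathcal O$. It also holds for formal germs and for general reductions to positive characteristic.

An *exact twistor deformation* of $(X,L,\alpha)$ over a field $k$ (cf. [Kal 2, §2.1]) is a formal deformation $(\mathcal X,\mathcal L)$ over $k[[t]]$ with local relative $1$-forms $\alpha_i$ lifting $\alpha$, such that
$$\alpha_i-\alpha_j=t\,d\log g_{ij}$$
for transition functions $g_{ij}$ of $\mathcal L$.

**Lemma (1.5).** (1) *Let $X$ be a smooth variety over any field with $H^1(\mathcal O)=H^2(\mathcal O)=0$ and $d\alpha$ nondegenerate. An exact twistor deformation exists. The pair $(\mathcal X,\mathcal L)$ is unique up to isomorphism, formally and to each finite order.*

(2) *For an algebraic model, the deformations $\mathcal X$ and $\mathcal X^+$ are projective over the same $t$-adically complete ring $\mathcal R$, with $\mathcal R/t=R_0$. Both are isomorphic to $\operatorname{Spec}\mathcal R$ over $t\ne0$. Hence $t^N\in H^0(\mathcal L)\cdot H^0(\mathcal L^{-1})$ for some $N$.*

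*Proof.* (1) Allow an extra term $df_{ij}$ in the formula, where $(f_{ij})$ is an additive cocycle divisible by $t$. It can be removed at the end, since $H^1(\mathcal O)=0$.

In passing from one order to the next, a local isomorphism is given by a vector field $\xi$, a lift of $\xi$ to $L$, and a function $\varphi$. It changes the form by
$$\operatorname{Lie}_\xi\alpha+d\varphi=\iota_\xi d\alpha+d(\varphi+\alpha(\xi)).$$
Every $1$-form arises in this way, so any two extensions are locally isomorphic. Their sheaf of automorphisms is an extension of $\mathcal O$, recording $\varphi+\alpha(\xi)$, by $\mathcal O$, recording the lift. Its $H^2$ and $H^1$ vanish, which gives existence and uniqueness.

(2) By $(*)$ and (1), the two deformations agree on $U$. They therefore have the same ring of functions $\mathcal R$ and the same sections of $\mathcal L^j$. They are algebraized by $\mathcal L$ and $\mathcal L^{-1}$ respectively. The forms $\alpha_i$ show that $t$ kills the Atiyah class of $\mathcal L$ relative to $\mathcal R$. So $\mathcal L$ has degree zero on every contracted curve over $t\neq0$, and there is no such curve. ∎

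**Lemma (1.6).** *Let $\mathfrak m\subset R_0$ be a maximal ideal in an algebraic model. After spreading out over a suitable finitely generated ring, there is a constant $c$ such that every reduction $R_k$ to a finite field $k$ of characteristic $p$ satisfies*
$$\dim_kR_k/\bigl(\{R_k,R_k\}+\mathfrak m^{[p]}\bigr)\le c .$$
*Here $\mathfrak m^{[p]}$ is generated by the $p$-th powers of elements of $\mathfrak m$.*

*Proof.* Write $R_0=\mathbf C[x_1,\dots,x_e]/J$ with $\mathfrak m=(x_i)$. In the Weyl algebra $\mathcal D$, let $I$ be the right ideal generated by $J$ and by lifts of the vector fields $\{x_i,\cdot\}$. The characteristic variety of $\mathcal D/I$ lies in the union of the conormal bundles of the leaves, so $\mathcal D/I$ is holonomic [E-S].

Give $x_i$ and $\partial_i$ the weights $w_i$ and $-w_i$, with the $w_i$ linearly independent over $\mathbf Q$. Let $I_0$ be the ideal spanned by the lowest weight terms of elements of $I$. Then $\mathcal D/I_0$ is again holonomic [S-S-T, Theorem 2.2.1].

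Since $I_0$ is $\mathbf Z^e$-graded, left multiplication by $x_i\partial_i$ is an endomorphism of $\mathcal D/I_0$. Holonomic modules have finite-dimensional endomorphism algebras. So $b_i(x_i\partial_i)\in I_0$ for some monic polynomial $b_i$, and there is $P_i\in I$ with
$$P_i(x^u)=b_i(u_i)\,x^u+(\text{monomials of larger weight})$$
for all $u$.

Spread out these operators. The image of $P_i(k[x])$ in $R_k$ lies in $\{R_k,R_k\}$. By descending induction on the weight in $k[x]/(x_1^p,\dots,x_e^p)$, our quotient is spanned by the $x^u$ with $0\le u_i<p$ and $b_i(u_i)=0$ in $k$ for all $i$. Take $c=\prod\deg b_i$. ∎

## §2.

In this section we work with a formal germ over $R$, and drop the subscript $R$.

**(2.1)** Let $y\in\operatorname{Spec}R$ have height $2m>0$. The geometric fibres $F$ and $F^+$ over $y$ have dimension at most $m$. Put $\mathcal O(a,b)=q^*L^a\otimes q^{+*}L^{-b}$. For a coherent sheaf $T$ on $F\times F^+$, define $r(T)$ and $d(T)$ by
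$$\chi(T(a,b))=r(T)\,a^mb^m+m\,d(T)\,a^{m-1}b^m+(\text{other monomials}).$$
For a sheaf on $F$, use $\chi(T\otimes L^a)=r\,a^m+m\,d\,a^{m-1}+\cdots$ instead.

The numbers $r$ and $d$ are additive and have bounded denominators. We have $r\ge0$, and $r=0$ implies $d\ge0$. When $r>0$ put $\mu=d/r$.

Let $K$ be a sheaf of pure dimension $2n$ on $\hat X$. Its *top* and *socle* at $y$ are the sheaves on $F\times F^+$ obtained from $K\otimes_Rk(y)$ and $\mathcal Hom_{R_y}(k(y),K\otimes R_y)$ by extending scalars. The socle is zero or pure of dimension $2m$. We say that $K$ has *type $(\lambda_1,\lambda_2)$* if, for all such $y$,

- every quotient $T$ of the top satisfies $d(T)\ge\lambda_1r(T)$;
- every subsheaf $T$ of the socle satisfies $d(T)\le\lambda_2r(T)$.

For irrational $\lambda$, we call $K$ *$\lambda$-stable* if it has type $(\lambda,\lambda)$. The conditions are empty unless $\dim F=\dim F^+=m$. By semismallness this happens for only finitely many $y$.

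**(2.2)** A *smoothing* of the germ consists of a complete local ring $\mathcal R$, flat over $\mathbf C[[t]]$ with $\mathcal R/t=R$, and flat deformations
$$\mathcal X\to\operatorname{Spec}\mathcal R\leftarrow\mathcal X^+$$
of the germ, where both maps are projective and are isomorphisms over $t\ne0$. Smoothings exist by (1.3) and (1.5).

Both maps are isomorphisms over the open set $\mathcal U=U\cup\{t\neq0\}$. Let $\Gamma$ be the closure of $\mathcal U$ in $\mathcal X\times_{\mathcal R}\mathcal X^+$. A *lattice* is a coherent subsheaf $\mathcal K\subset\mathcal O_\Gamma[1/t]$ which equals $\mathcal O$ on $\mathcal U$ and whose central fibre $\mathcal K/t\mathcal K$ is pure. The central fibre is thus a flat limit of the structure sheaves of the graphs. The type and stability of a lattice are those of its central fibre.

The bundle $\mathcal O(1,1)$ extends to $\Gamma$, and by $(*)$ it is trivial on $\mathcal U$. Twisting a lattice by it adds $1$ to both entries of the type.

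**Lemma (2.3).** *Let $\mathcal K$ and $\mathcal K'$ be lattices of types $(\lambda_1,\lambda_2)$ and $(\lambda_1',\lambda_2')$, with $\mathcal K'\not\subset\mathcal K$. Let $y$ be a generic point of the image in $\operatorname{Spec}R$ of the support of $(\mathcal K+\mathcal K')/\mathcal K$. Let $T$ be the localization of this sheaf at $y$. Then $y$ has positive even height, and*
$$\lambda'_1\le\mu(T)\le\lambda_2 .$$

*Proof.* The sheaf $T$ is killed by a power of the maximal ideal $\mathfrak n$ of $\mathcal R_y$. Filter it by the annihilators of the ideals $\mathfrak n^j$. The graded pieces embed in direct sums of the annihilator of $\mathfrak n$ in the localization of $t^{-1}\mathcal K/\mathcal K\cong\mathcal K/t\mathcal K$. By purity they have dimension $\operatorname{ht}y$, so this height is even by semismallness.

Now $r(T)$ and $d(T)$ are defined by additivity. Refining the filtration, we obtain subsheaves of the socle as graded pieces. Hence $\mu(T)\le\lambda_2$.

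On the other hand, $T$ is a quotient of $\mathcal K'\otimes\mathcal R_y$. Its filtration by the $\mathfrak n^jT$ refines to one whose pieces are quotients of the top of $\mathcal K'/t\mathcal K'$. Hence $\mu(T)\ge\lambda_1'$. ∎

As $\mu(T)$ is rational, a smoothing has at most one $\lambda$-stable lattice.

**(2.4)** A vector bundle is *tilting* if it generates the derived category and has no higher self-extensions. A *tilting pair* consists of tilting bundles $E$ on $X$ and $E^+$ on $X^+$ with an isomorphism over $U$. They have the same endomorphism algebra $A$. Put
$$K=E^{+\vee}\otimes^{\mathbf L}_AE,\qquad K^D=E^\vee\otimes^{\mathbf L}_AE^+ .$$
Both are canonically $\mathcal O$ over $U$, and $K^D$ is the kernel attached to the dual pair.

By (1.2), $E$ and $E^+$ come from an algebraic model. So does the pair, because finite modules over a local ring with isomorphic completions are isomorphic.

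We call the pair *$(\lambda,\varepsilon)$-balanced* if the following holds for every $y$ as in (2.1). Quotients of $E|_F$ satisfy $d\ge(\lambda-\varepsilon)r$, and quotients of $E^\vee|_F$ satisfy $d\ge(-\lambda-\varepsilon)r$.

**Lemma (2.5).** (1) *The complexes $K$ and $K^D$ are mutually dual Cohen–Macaulay sheaves of dimension $2n$ on $\hat X$, and $\operatorname{End}K=R$. On an algebraic model they are kernels of mutually inverse equivalences.*

(2) *In every smoothing, $K$ is the central fibre of a lattice.*

(3) *If the pair is $(\lambda,\varepsilon)$-balanced, then $K$ has type $(\lambda-\varepsilon,\lambda+\varepsilon)$.*

*Proof.* (1) Work on an algebraic model. The two convolutions are $E^\vee\otimes^{\mathbf L}_AE$ and $E^{+\vee}\otimes^{\mathbf L}_AE^+$, which are the structure sheaves of the diagonals.

Under the tilting equivalence for $X\times X^+$, the object $K$ corresponds to the bimodule $A$. So its endomorphism ring is the centre $R_0$ of $A$. By Grothendieck duality, $K^\vee[2n]$ corresponds under the dual tilting bundle to $\mathbf R\mathrm{Hom}_{R_0}(A,R_0)\cong A$. Thus $K^\vee[2n]\cong K^D$.

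Both $K$ and $K^D$ lie in degrees $\le0$. Their supports have codimension at least $2n$, so by duality they also lie in degrees $\ge0$. They are therefore dual Cohen–Macaulay sheaves. As tensor products over an $R_0$-algebra, they are $\mathcal O_{\hat X}$-modules.

(2) The bundles extend to $\mathcal E$ on $\mathcal X$ and $\mathcal E^+$ on $\mathcal X^+$. By $(*)$ for $\mathcal End\,E$, their isomorphism on $U$ extends to all orders in $t$. Hence $H^0(\mathcal E)\cong H^0(\mathcal E^+)$, and the bundles agree on $\mathcal U$. Their common endomorphism algebra $\tilde A$ is a flat deformation of $A$.

The derived reduction of $\mathcal E^{+\vee}\otimes^{\mathbf L}_{\tilde A}\mathcal E$ modulo $t$ is the sheaf $K$. So $\mathcal E^{+\vee}\otimes_{\tilde A}\mathcal E$ has no $t$-torsion and is the required lattice.

(3) A quotient $T$ of the top of $K$ is a quotient of $E|_F\boxtimes E^{+\vee}|_{F^+}$. For $b\gg0$, the sheaf $q_*T(0,b)$ is a quotient of a direct sum of copies of $E|_F$. It therefore satisfies $d\ge(\lambda-\varepsilon)r$. Taking the coefficient of $b^m$ gives the same inequality for $T$. Likewise, quotients of the top of $K^D$ satisfy $d\ge(-\lambda-\varepsilon)r$.

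Write $T^D=\mathcal Hom(T,\omega_{F\times F^+})$. By (1), the socle of $K$ is the dual, in this sense, of the top of $K^D$. For a nonzero subsheaf $T$ of the socle, the top of $K^D$ therefore maps to $T^D$ with cokernel of dimension $<2m$. Hence $\mu(T^D)\ge-\lambda-\varepsilon$. Since $T$ is pure, the other cohomology sheaves of its derived dual have dimension $\le2m-2$. Serre duality then gives $\mu(T^D)=-\mu(T)$. ∎

## §3.

**Theorem (3.1).** *For every formal germ, every real $\lambda$ and every $\varepsilon>0$, there is a $(\lambda,\varepsilon)$-balanced tilting pair.*

**(3.2)** *Outline of the proof.* In characteristic $p$ we deform $\mathrm{Fr}_*\mathcal O_X$ to an Azumaya algebra. Its Morita equivalent twists give bundles whose slopes differ by multiples of $1/p$. Almost all of them are generators, by (1.6). Quotient modules of the algebra specialize to quotients of $\mathcal O_X$, and Frobenius divides slopes by $p$. This gives the estimate. Finally we lift to characteristic zero.

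**(3.3)** Let $R$ be the completion at a point $o$ of an algebraic model. By (1.2) we may assume that there are line bundles $M_1,\dots,M_\rho$ on $X$ whose classes span $N^1(X_R/R)$.

Fix $N$ as in (1.5) and $c$ as in (1.6). Fix also exact sequences
$$0\to G_i\to(L^{-e_i})^{\oplus b_i}\to G_{i-1}\to0\qquad(1\le i\le n+1)\tag{$**$}$$
with $G_0=\mathcal O_X$, $e_i>0$ and $H^1(G_{i-1}\otimes L^{e_i})=0$. Do the same on $X^+$ with $L^{-1}$ in place of $L$. Let $\ell$ bound all the $e_i$.

Spread out these data over a smooth finitely generated $\mathbf Z$-algebra $\Lambda\subset\mathbf C$. Include the twistor deformation and the expression for $t^N$, both modulo $t^{N+1}$. We may assume that semismallness, the codimension bounds and the cohomology vanishings persist in all fibres. In particular
$$H^{>0}(X,L^j)=H^{>0}(X^+,L^{-j})=0\qquad(j\ge0).$$

There is a constant $C$ such that $d(T)\ge-C\,r(T)$ for every geometric fibre $F$ of this family, in any characteristic, and every quotient $T$ of $\mathcal O_F$. Here $r$ and $d$ are computed with any $m\ge\dim F$. Indeed, only $m=\dim F$ matters. Take a finite projection $\pi:F\to\mathbf P^m$ by a fixed power of $L$. The regularity of $\mathcal O_F$ is bounded, so a fixed twist of $\pi_*T$ is globally generated and has nonnegative degree.

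Now reduce to a finite residue field $k$ of $\Lambda$ of large characteristic $p$. We keep the same notation. By (1.5)(1) there are twistor deformations $\mathcal X$ and $\mathcal X^+$ over a common ring $\mathcal R$. Sections of $\mathcal L$ modulo $t^{N+1}$ lift on $\mathcal X$, and sections of $\mathcal L^{-1}$ lift on $\mathcal X^+$. So we still have $t^N\in H^0(\mathcal L)H^0(\mathcal L^{-1})$.

Consequently $\mathcal L$ is trivial locally over $\operatorname{Spec}\mathcal R[1/t]$, and both projections are isomorphisms there. Thus $\mathcal X$ and $\mathcal X^+$ agree outside closed subsets of codimension $\ge3$. This gives
$$H^1(\mathcal X,\mathcal L^j)=H^1(\mathcal X^+,\mathcal L^j)=0\qquad\text{for all }j\in\mathbf Z .$$

**(3.4)** A prime will denote the Frobenius twist. Let $\mathcal X'_h$ be the completed base change of $\mathcal X'$ along
$$k[[t^p]]\to k[[t,h]],\qquad t^p\mapsto t^p-h^{p-1}t .$$
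It is projective over the corresponding base change $S$ of $\mathcal R'$. We use the following result ([B-K, Theorem 1.23], as applied in [Kal 2, Proposition 2.6]).

> *For an exact twistor deformation with $H^{>0}(\mathcal O)=0$ over a perfect field of odd characteristic, there is a coherent $h$-flat sheaf of algebras $\mathcal A$ on $\mathcal X'_h$ with $\mathcal A/h=\mathrm{Fr}_*\mathcal O_{\mathcal X}$, such that $h^{-1}[\ ,\ ]$ induces the Poisson bracket.*

The invariant $1$-form required in [Kal 2] on the $\mathbf G_m$-torsor of $\mathcal L$ is $\alpha_i+t\,d\log z_i$, where $z_i$ is the fibre coordinate. It lifts to an absolute form because $H^1(\mathcal O)=0$. We do not use the assertion made there that $\mathcal A[1/h]$ splits.

The algebra $\mathcal A$ is locally free of rank $p^{2n}$. It is Azumaya where $h\ne0$. Indeed, left multiplications and the operators $h^{-1}[x,\cdot]$ reduce to functions and Hamiltonian vector fields, and these generate the endomorphism algebra of $\mathrm{Fr}_*\mathcal O$.

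Since $H^1(\mathcal O)=H^2(\mathcal O)=0$, each line bundle $M$ on $X$ deforms uniquely to a locally free right $\mathcal A$-module $\mathcal A_M$ of rank one. By uniqueness, $\mathcal A_{M\otimes H^p}\cong\mathcal A_M\otimes H'$ for every line bundle $H$. Put $\mathcal B_M=\mathcal End_{\mathcal A}(\mathcal A_M)$. It is another quantization of $\mathcal O_{\mathcal X}$, and has no higher cohomology.

These sheaves pass to the flopped side. Let $\iota$ be the inclusion of the common open set into $\mathcal X'^+_h$. Its complement has codimension $\ge3$, also within $h=0$. So $R^1\iota_*\mathcal A_M$ is coherent and $R^1\iota_*(\mathcal A_M/h)=0$. By Nakayama's lemma $R^1\iota_*\mathcal A_M=0$. Hence $\mathcal A_M^+:=\iota_*\mathcal A_M$ is locally free and deforms the transform of $M$. Homomorphisms between these modules are the same on both sides.

Let $\kappa$ be an algebraic closure of $k((h))$, and $R_\kappa$ the completion of $R'_k\otimes\kappa$ at $o$. For each $\nu\in\mathbf F_p$ we have homomorphisms
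$$S\to S/(t-\nu h)=R'_k[[h]]\to R_\kappa ,$$
of which the second is flat. Call $(\nu,M)$ *good* if, after this base change, each $\mathcal A_{M\otimes L^j}$ with $|j|\le\ell$ is a summand of a direct sum of copies of $\mathcal A_M$. Otherwise call it *bad*.

**Lemma (3.5).** *For each $M$, at most $c'=(2\ell+1)\ell Nc$ values of $\nu$ are bad.*

*Proof.* Fix $j$. Put $B=\operatorname{End}(\mathcal A_{M\otimes L^j})$, and let $I\subset B$ be the ideal spanned by the maps which factor through $\mathcal A_M$. By the vanishing of $H^1$ in (3.3), we have $B/h=\mathcal R$, and all sections of $\mathcal L^{\pm j}$ lift to homomorphisms between the two modules. Hence $t^{\ell N}\in I+hB$.

Let $\mathfrak m'\subset\mathcal R'$ be the maximal ideal of $o$, and put
$$H=B/\bigl(I+\mathfrak m'B+h^{-1}[B,B]\bigr),$$
where $[B,B]$ is the linear span of the commutators. This is a finite module over $k[[t,h]]/(t^p-h^{p-1}t)$. By (1.6), $\dim H/(t,h)\le c$. Since $t^{\ell N}$ kills $H/h$, the rank of $H$ over $k[[h]]$ is at most $\ell Nc$.

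On the other hand,
$$H\otimes_{k[[h]]}\kappa=\bigoplus_{\nu}Q_\nu/[Q_\nu,Q_\nu],$$
where $Q_\nu$ is the fibre of $B/I$ at the closed point of $\operatorname{Spec}R_\kappa$ for the parameter $\nu$. A nonzero finite-dimensional $\kappa$-algebra has a nonzero trace. So $Q_\nu=0$ for all but at most $\ell Nc$ values of $\nu$. When $Q_\nu=0$, Nakayama's lemma shows that $I$ becomes the unit ideal over $R_\kappa$, which is the required splitting. ∎

**Lemma (3.6).** *If $(\nu,M)$ is good, then over $R_\kappa$ the modules $\mathcal B_M\otimes L'^{\,i}$ with $i\ge0$ lie in the thick subcategory generated by $\mathcal B_M$. The same holds on the flopped side for $i\le0$.*

*Proof.* Twist $(**)$ by $M\otimes L^j$. The vanishing of $H^1(G_{i-1}\otimes L^{e_i})$ allows us to lift these sequences successively to sequences of $\mathcal A$-modules. The resulting class in $\operatorname{Ext}^{n+1}$ vanishes, since the fibres have dimension $\le n$. So $\mathcal A_{M\otimes L^j}$ lies in the thick subcategory generated by the $\mathcal A_{M\otimes L^{j-e}}$ with $1\le e\le\ell$.

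By goodness and induction, over $R_\kappa$ it lies in the thick subcategory generated by $\mathcal A_M$, for all $j\ge0$. Take $j=pi$ and apply $\mathcal Hom_{\mathcal A}(\mathcal A_M,\cdot)$. The argument on the flopped side is the same. ∎

**(3.7)** Fix $m\ge1$ and a polynomial $P(a)=r\,a^m+m\,d\,a^{m-1}+\cdots$ with $r>0$ and $d<-(C/p)\,r$. Let $\Sigma_P$ be the set of points of the base where the geometric fibre of $\mathcal B_M$ has a left or right quotient module with Hilbert polynomial $P$ with respect to $L'$. It is closed, by properness of Quot schemes, and its formation commutes with base change.

We claim that $\Sigma_P$ has codimension at least $2m+2$ in $\operatorname{Spec}R_\kappa$.

First put $t=h=0$. The algebra is then $\mathrm{Fr}_*\mathcal O_X$, so a quotient as above is a quotient $\mathcal O_Z$ of the structure sheaf of $X$, supported on a geometric fibre $F$. The ideal of $F$ is generated by functions from the base. So $\mathcal O_Z$ is filtered by quotients of $\mathcal O_F$. If $\dim F\le m$, then $d(\mathcal O_Z)\ge-C\,r(\mathcal O_Z)$ by (3.3). But $\mathrm{Fr}^*L'=L^p$, so $P(a)=\chi(\mathcal O_Z\otimes L^{pa})$ and $d/r\ge-C/p$. This is a contradiction.

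Thus, at $t=h=0$, the set $\Sigma_P$ lies in the locus where $\dim F>m$. That locus has codimension $\ge2m+2$. The same bound holds in $\operatorname{Spec}R'_k[[h]]$, because $h$ is a nonzerodivisor in the Jacobson radical. It is preserved by flat base change, and the claim follows.

**(3.8)** *End of the proof.* Let $W$ be the ring of Witt vectors of $\kappa$. The Frobenius twist is the fibre of our family at the point
$$\Lambda\to k\xrightarrow{\mathrm{Fr}}k\subset\kappa .$$
Lift this to an injection $\Lambda\to W$, by choosing algebraically independent lifts of étale coordinates. Since $W$ has the cardinality of $\mathbf C$, it embeds in $\mathbf C$ over $\Lambda$. Let $R_W$ be the completed local ring at $o$ of the family over $W$. Then $R_W/p=R_\kappa$, and $R_W\to R$ is flat.

*Choice of $\nu$.* For $M=\bigotimes M_i^{x_i}$, goodness depends only on $x\in(\mathbf Z/p)^\rho$. By (3.5), there is a $\nu$ for which at most $c'p^{\rho-1}$ classes $x$ are bad. Fix this $\nu$.

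*Lifting.* Since $H^2(\mathcal A/\mathcal O)=0$, the Azumaya algebra $\mathcal A$ lifts from $R_\kappa$ to $R_W$. Since $H^2(\mathcal B_M)=0$, each module $\mathcal A_M$ lifts with it. Similarly $\mathcal B_M^+$ lifts. By $(*)$ we have $H^1(U,\mathcal B_M/\mathcal O)=0$. So the lifts of $\mathcal B_M$ and $\mathcal B^+_M$ agree on $U$ modulo all powers of $p$, compatibly. They therefore have the same algebra of global sections. Now base change to $R$.

*Splitting.* Let $F_o$ be the closed fibre. The exponential sequence shows that $\operatorname{Pic}X_R\to H^2(F_o,\mathbf Z)$ is onto. By the Kummer sequence and proper base change, $\operatorname{Br}X_R$ has no $p$-torsion once $H^3(F_o,\mathbf Z)$ has none. For large $p$ we can therefore write
$$\mathcal A=\mathcal End\,E_0,\qquad\mathcal A_M=\mathcal Hom(E_0,E_M),\qquad\mathcal B_M=\mathcal End\,E_M .$$
The algebra $\mathcal B^+_M$ is generically split on a regular scheme, so it equals $\mathcal End\,E^+_M$ for some bundle $E_M^+$. After twisting $E_M^+$ by a line bundle, it agrees with $E_M$ on $U$.

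*Tilting.* The higher cohomology of $\mathcal B_M$ still vanishes, by Nakayama's lemma and flat base change. Suppose $(\nu,M)$ is good. For $i\ge0$, the counit
$$\mathbf R\Gamma(\mathcal B_M\otimes L^i)\otimes^{\mathbf L}_{\Gamma(\mathcal B_M)}\mathcal B_M\to\mathcal B_M\otimes L^i$$
is an isomorphism over $R_\kappa$ by (3.6). Its cone over $R_W$ is bounded above with coherent cohomology, so it vanishes by Nakayama's lemma. Hence an object on $X_R$ which is right orthogonal to $E_M$ is right orthogonal to all $E_M\otimes L^i$ with $i\geq 0$, and is zero. The same holds on $X_R^+$. So $(E_M,E_M^+)$ is a tilting pair.

*Slopes.* Write $s(E)=c_1(E)/\operatorname{rk}E\in N^1(X_R/R)$. The norm formula gives
$$\det\mathrm{Fr}_*M\cong\det\mathrm{Fr}_*\mathcal O\otimes M'^{\,p^{2n-1}}.$$
Line bundles deform uniquely, so $s(E_M)=s(E_0)+M/p$.

Choose $0<\delta<1/2$, independently of $p$, such that $\frac\varepsilon2L+\sum u_iM_i$ is ample whenever all $|u_i|\le\delta$. For large $p$, at least $(\delta p)^\rho$ classes $x$ have a representative with
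$$s(E_M)-\lambda L=\sum u_iM_i,\qquad|u_i|\le\delta .$$
This number exceeds $c'p^{\rho-1}$, so one such representative is good. Put $E=E_M$ for it.

By the argument at the end of (3.7), with $p$ in place of $h$, each $\Sigma_P$ has codimension $\ge2m+2$ over $R_W$, and hence over $R$. So it contains no point $y$ of height $2m$. Let $T$ be a quotient of $E|_F$ at such a point, with $r(T)>0$. Then $T\otimes E^\vee$ is a quotient module of $\mathcal B_M|_F$. By Riemann–Roch,
$$-\frac Cp\le\mu(T\otimes E^\vee)=\mu(T)-\frac{s(E)\cdot L^{m-1}\cdot[T]}{L^m\cdot[T]}\le\mu(T)-\lambda+\frac\varepsilon2 .$$
For $p>2C/\varepsilon$ this gives $\mu(T)\ge\lambda-\varepsilon$. Quotients of $E^\vee|_F$ are treated in the same way, using modules on the other side. ∎

## §4.

We now identify the local kernels and glue them. Fix an irrational $\lambda$.

**Proposition (4.1).** *Every formal germ has a tilting pair for which $K$ is $\lambda$-stable and $K^D$ is $(-\lambda)$-stable.*

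*Proof.* Choose a smoothing, and $(\lambda,\varepsilon_i)$-balanced pairs with $1/2>\varepsilon_i\to0$. By (2.5) they give lattices $\mathcal K_i$ of type $(\lambda-\varepsilon_i,\lambda+\varepsilon_i)$. By (2.3),
$$\mathcal K_1(1,1)\subset\mathcal K_i\subset\mathcal K_1(-1,-1).$$

Suppose $\mathcal K_i\not\subset\mathcal K_j$. The sheaf $T$ of (2.3) is a localization of a subquotient of the fixed sheaf $\mathcal K_1(-1,-1)/\mathcal K_1(1,1)$, at one of finitely many points. So $r(T)$ is bounded, and $\mu(T)$ has bounded denominator. Yet $|\mu(T)-\lambda|\le\max(\varepsilon_i,\varepsilon_j)$. This is impossible for large $i$ and $j$.

The sequence $\mathcal K_i$ is therefore eventually constant, and its limit has type $(\lambda,\lambda)$. The same argument applies to the dual pairs, which are $(-\lambda,\varepsilon_i)$-balanced. ∎

**(4.2)** Return to the global flop, and let $o\in\bar X$. Extend the pair of (4.1) to an algebraic model at $o$. The base of the model has finitely many scheme points of height $2m$ with $m$-dimensional fibre, as $m>0$ varies. Shrink it so that all of them specialize to $o$.

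The points with this property in a completed local ring are exactly the generic points over them. Tops and socles commute with this base change. The inequalities of (2.1) do not depend on the algebraically closed field used. Hence the kernel is $\lambda$-stable on *every* formal germ of the model.

We obtain an open cover of $\bar X$ and a local kernel over each member, trivialized over $U$. Let $K$ and $K'$ be two of them. On any common formal germ, choose a smoothing. By (2.5)(2) and (2.3), $K$ and $K'$ are central fibres of the same lattice.

By (2.5)(1), restriction to $U$ therefore identifies the direct image of $\mathcal Hom(K,K')$ with $\mathcal O_{\bar X}$, since this can be checked after completion. The section $1$ is an isomorphism. These isomorphisms satisfy the cocycle condition by uniqueness, so the local kernels glue to a sheaf $K_\lambda$. Likewise the sheaves $K^D$ glue to $K_{-\lambda}$.

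The supports are proper over $X$ and $X^+$. By (2.5)(1) and relative GAGA, the two convolutions of $K_\lambda$ and $K_{-\lambda}$ are, locally over $\bar X$, the structure sheaves of the diagonals. So they are line bundles on the diagonals. They are trivial over $U$, hence trivial. We have proved the following.

**Theorem (4.3).** *Let $X\to\bar X\leftarrow X^+$ be a flop of symplectic type, and let $\lambda$ be irrational. There is a Cohen–Macaulay sheaf $K_\lambda$ on $X\times_{\bar X}X^+$, equal to $\mathcal O$ over $U$, with the following properties.*

(1) *The functor $\Psi_\lambda:D(X)\to D(X^+)$ is an equivalence. Its inverse has kernel $K_{-\lambda}$.*

(2) *Every smoothing of every formal germ has exactly one $\lambda$-stable lattice $\mathcal K_\lambda$. Its central fibre is the restriction of $K_\lambda$ to the germ.*

*Property* (2) *determines $K_\lambda$, with its trivialization over $U$, up to unique isomorphism.*

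By (2.3) the lattices $\mathcal K_\lambda$ decrease as $\lambda$ increases, and $\mathcal K_{\lambda+1}=\mathcal K_\lambda(1,1)$. They may be regarded as the Harder–Narasimhan filtration of $\mathcal O_\Gamma[1/t]$.

**Corollary (4.4).** *Let $X$ and $X'$ be bimeromorphic compact irreducible hyperkähler manifolds with $b_2\ge6$, not necessarily projective. Then $D(X)$ and $D(X')$ are equivalent.*

*Proof.* The Kähler cones of the bimeromorphic models of $X$ are the chambers of a convex open cone, cut by a locally finite set of walls $z^\perp$ with $z$ an integral $(1,1)$-class ([Ma, §5], [A-V]; see also [A-S-V]). Using a general segment, we reduce to models $X$ and $X^+$ whose cones share a wall.

When $b_2>5$, a face $\tau$ of the Kähler cone which meets the positive cone and has dimension greater than $2$ gives a bimeromorphic morphism contracting exactly the curves in $\tau^\perp$ [B-L, Theorem 1.4]. Our wall has dimension $b_2-3\geq 3$. So there are contractions $f$ of $X$ and $f^+$ of $X^+$, contracting exactly the curves with class proportional to $z$.

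Let $\beta$ be a very general class in the wall. It is nef on both sides, so its two pull-backs to a common resolution agree by the negativity lemma. Hence the two maps from the resolution contract the same curves, and $f$ and $f^+$ have the same target.

Choose $L$ with $c_1(L)=\pm z$ such that, for small $\epsilon>0$, the class $\beta+\epsilon c_1(L)$ is Kähler on $X$ and $\beta-\epsilon c_1(L)$ is Kähler on $X^+$. The class $\beta$ vanishes on the fibres, whose $H_2$ is spanned by curves. So $L$ is $f$-ample and $L^{-1}$ is $f^+$-ample.

An exceptional divisor would be negative on a contracted curve on each side. These curves are multiples of $z$ with opposite signs, so there is no exceptional divisor. Theorem (4.3) now applies. ∎

All known irreducible hyperkähler manifolds have $b_2\ge7$.

## §5.

Property (2) of Theorem (4.3) makes no reference to quantization, and it can be used to compute the kernel.

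**(5.1)** Consider a Mukai flop along a $\mathbf P^m$-bundle, as in [Na 1, §§4, 5]. Its formal germs at singular points are those of the flop of $T^*\mathbf P^m$, multiplied by a smooth germ of even dimension. So it is of symplectic type.

The standard flop of $\mathcal O_{\mathbf P^m}(-1)^{\oplus(m+1)}$ gives a smoothing, in which $\Gamma$ is the common blow-up and $\mathcal O_\Gamma/t=\mathcal O_{\hat X}$. At the generic point of the singular locus, the top of $\mathcal O_{\hat X}$ is $\mathcal O_{\mathbf P^m\times\mathbf P^m}$ and its socle is $\mathcal O(-1,-1)$. Their slopes are $(m+1)/2$ and $(m-1)/2$. Hence
$$K_\lambda=\mathcal O_{\hat X}\qquad\text{for }|\lambda-m/2|<1/2 ,$$
and $\Psi_\lambda$ is Namikawa's functor.

In general, let $\Gamma$ be regular in codimension one. Write $K_\Gamma$ for its relative canonical divisor over $\operatorname{Spec}\mathcal R$, and $H$ for the divisor of the rational section $1$ of $\mathcal O(1,1)$. Both are supported outside $\mathcal U$.

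**Theorem (5.2).** *Consider a formal germ for which $\hat X$ is generically reduced, and an integer $e$. Assume that, whenever $y$ has height $2m>0$ and $\dim F=\dim F^+=m$, the reduced fibres $F$ and $F^+$ are smooth, $\operatorname{Pic}F=\mathbf Z L$, and $\omega_F\cong L^{-i(y)}$ with $i(y)\not\equiv e\pmod2$. Then, for every smoothing and every irrational $\lambda$ with $|\lambda-e/2|<1/2$, the divisor $\frac12(K_\Gamma+eH)$ is integral and*
$$\mathcal K_\lambda=\mathcal O_\Gamma\bigl(\tfrac12(K_\Gamma+eH)\bigr).$$
*In particular this sheaf is Cohen–Macaulay, and its central fibre is the kernel of an equivalence.*

*Proof.* Since $\hat X$ is generically reduced, $\Gamma$ is regular in codimension one, with $t$ a uniformizer along each component of the central fibre. The Cohen–Macaulay lattice $\mathcal K_\lambda$ is therefore $\mathcal O_\Gamma(B)$ for a divisor $B$ supported outside $\mathcal U$.

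We first show that $B$ is constant in the given interval. Suppose $\lambda<\lambda'$ and $\mathcal K_{\lambda'}\ne\mathcal K_\lambda$. Localize $T=\mathcal K_\lambda/\mathcal K_{\lambda'}$ as in (2.3). At the generic point of the fibre it is $\mathcal O/t^j$ for some $j\geq 1$.

The sheaf $T_1=t^{j-1}T$ is both a subsheaf and a quotient of $T$. The proof of (2.3) therefore gives $\lambda\le\mu(T_1)\le\lambda'$. But $T_1$ is torsion free of rank one on the smooth variety $F\times F^+$. By Riemann–Roch, $\mu(T_1)\in i(y)/2+\mathbf Z$. The interval $|\lambda-e/2|<1/2$ contains no such number.

Next, $\mathcal Hom(\mathcal K_\lambda,\omega_\Gamma)$ is a lattice with central fibre $K^D$, so it equals $\mathcal K_{-\lambda}$. Hence
$$\mathcal K_\lambda=\mathcal K_{e-\lambda}=\mathcal Hom(\mathcal K_\lambda,\omega_\Gamma)(e,e).$$
This says that $2B=K_\Gamma+eH$. ∎

**(5.3)** The theorem applies to the stratified Mukai flops $T^*(G/P)\dashrightarrow T^*(G/P^-)$ of the following types (see [C-F] for their geometry).

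| Type | Fibres $F$ | Indices $i(y)$ | Parity of $e$ |
|---|---|---|---|
| $A$: $G(k,N)$, $2k<N$ | $G(s,N-2k+2s)$, $1\le s\le k$ | $N-2k+2s$ | that of $N+1$ |
| $D_{2k+1}$ | spinor varieties of $D_{2s+1}$, $1\le s\le k$ | $4s$ | odd |
| $E_{6,I}$ | $\mathbf P^5$ and $E_6/P_1$ | $6$ and $12$ | odd |

In each case the stabilizer of a point of $\bar X$ has an open orbit on $F\times F^+$. So $G$ has an orbit of dimension $2n$ in each component of $\hat X$. The scheme $\hat X$ is the zero fibre of a moment map on $X\times X^+$, and this map has rank $2n$ along such an orbit. Hence $\hat X$ is generically reduced. In type $A$, the formula of (5.2) should be compared with the kernel of [Ca], which is also the extension of a line bundle from an open subset.
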